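# Regional Stability and the Existence of the Topological Anderson Insulator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_m$ be a two-band Hamiltonian on $\mathbb Z^2$ whose gap closes at a Dirac point when the mass $m$ vanishes. Let $H_m:=A_m+\lambda V$, where $V$ is an i.i.d. on-site potential. Physicists predicted in 2009 that such a potential can turn a trivial insulator into a topological one.

We prove this prediction and locate the transition. For small $\lambda$ there is a critical mass $m_c=\kappa\lambda^2+O(\lambda^3\log(1/\lambda))$, with $\kappa$ explicit. The Fermi level is localized whenever $|m-m_c|\ge e^{-c/\lambda}$, and the Chern number is then determined by the sign of $m-m_c$.

The proof rests on a regional stability theorem, in which the noise may be exponentially larger than the gap. One step in its proof resembles an averaged form of the double-jump argument of Tran and Vu.

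## 1. Introduction

### 1.1. The problem

Let $T_e$, $e\in\{-1,0,1\}^2$, be $2\times2$ matrices with $T_{-e}=T_e^*$, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. On $\ell^2(\mathbb Z^2;\mathbb C^2)$, consider
$$(A_m\psi)(x)=\sum_eT_e\psi(x+e)+m\sigma_3\psi(x).$$
Its symbol is $h_m(k)=h(k)+m\sigma_3$, where $h(k)=\sum_eT_ee^{ik\cdot e}$.

**Definition 1.1 (Dirac family).** We call $(A_m)$ a *Dirac family* if $h(0)=0$ and there are $\theta,m_0\in(0,1]$ such that
$$|h_m(k)u|\ge\theta(|k|+|m|)|u|\qquad(k\in[-\pi,\pi]^2,\ |m|\le m_0,\ u\in\mathbb C^2).\tag{1}$$

The standard example is the Qi–Wu–Zhang (QWZ) model [QWZ],
$$h_m(k)=\sin k_1\,\sigma_1+\sin k_2\,\sigma_2+(m+w)\sigma_3,\qquad w=w_1+w_2,\quad w_j=1-\cos k_j.$$
Here $h_m^2=m^2+2(1+m)w+2w_1w_2$, so (1) holds with $\theta=1/\pi$ and $m_0=1/2$. Its Chern number is $0$ for $m>0$ and has modulus $1$ for $-2<m<0$.

**Definition 1.2 (Disorder).** Let $\xi$ be a real random variable with mean $0$, variance $1$ and $|\xi|\le b$. Set $(V\psi)(x)=v_x\psi(x)$, where the $v_x$ are i.i.d. Their common law is that of either $\xi I$ or $\operatorname{diag}(\xi,\xi')$, with $\xi'$ an independent copy of $\xi$.

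Throughout, $(A_m)$ is a Dirac family and $H_m:=A_m+\lambda V$.

Li, Chu, Jain and Shen [LCJS] discovered numerically that disorder can create a topological phase, which they named the *topological Anderson insulator*. Groth et al. [GWATB] explained the effect by a mass renormalization of order $\lambda^2$, and it has since been observed experimentally [St]. The mathematical problem is to show that, for some $m$ at which $A_m$ is trivial, $H_m$ is localized at the Fermi level and has nonzero Chern number. We know of no earlier proof for these lattice models with independent site disorder. Subsection 3.4 describes the closest results.

The difficulty is that the noise has size $\lambda$, while the relevant gaps have size $O(\lambda^2)$. Our answer is the following.

**Theorem 1.1 (Informal theorem).** *Weak disorder translates the clean phase diagram by a vector of size $O(\lambda^2)$, and spectral gaps become mobility gaps. This description is valid up to a distance $e^{-c/\lambda}$ from the new critical point.*

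**Notation.** The positive constants $C,c$, and those implicit in $O(\cdot)$, depend only on the Dirac family, the law of $v_0$, and a fixed parameter $\epsilon\in(0,1)$. We always assume that $\lambda>0$ is small enough. The $2\times2$ blocks of an operator $X$ are $X(x,y)$, and $\pi_x$ is the projection onto the site $x$.

### 1.2. Regional stability

Following Tran and Vu [TV], call a region of the real line *stable* if a perturbation preserves the number of eigenvalues in it. We need only regions that are initially empty.

For $0<|m|\le m_0$, let $I(m)$ be the open spectral gap of $A_m$ containing $0$. By (1) and $h_m(0)=m\sigma_3$,
$$(-\theta|m|,\theta|m|)\subset I(m)\subset(-|m|,|m|).$$
By Weyl's inequality, the endpoints of $I(m)$ are $1$-Lipschitz in $m$. The same inequality shows that part of $I(m)$ is stable if $b\lambda<\theta|m|$. It gives nothing when $|m|\ll\lambda$.

We will compare $H_m$ with a shifted operator $A_{m-m_c}+E_c$. Given a center $(m_c,E_c)$, define the double cone
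$$\mathcal C_\epsilon(r,r'):=\{(m,E):\ r\le|m-m_c|\le r',\ \ E-E_c\in(1-\epsilon)I(m-m_c)\}.$$
The two properties of $I(m)$ above give the following margin, for $0<|m-m_c|\le m_0/2$:
$$\begin{gathered}E-E_c\in(1-\epsilon)I(m-m_c),\qquad|m'-m|+|E'-E|\le\tfrac{\epsilon\theta}2|m-m_c|\\ \Longrightarrow\quad E'-E_c\in(1-\tfrac\epsilon2)I(m'-m_c).\end{gathered}\tag{2}$$

### 1.3. The stability theorem

We first describe the center. Consider the linear map
$$\ell(k,m,E):=k\cdot\nabla h(0)+m\sigma_3-E$$
from $\mathbb R^4$ to the Hermitian $2\times2$ matrices. It is a bijection. Indeed, by (1), $\ell(k,m,0)$ is invertible unless $(k,m)=0$. If $\ell(k,m,E)=0$, then $\ell(k,m+E,0)=E(I+\sigma_3)$ is singular. Hence $k=0$ and $m+E=0$, which forces $E=0$. Define
$$R:=\int_{[-\pi,\pi]^2}h(k)^{-1}\frac{dk}{(2\pi)^2},\qquad(k_*,\kappa,\nu):=\ell^{-1}\big(\mathbf E[v_0Rv_0]\big).\tag{3}$$

Let $A_m^L$ and $H_m^L$ be the corresponding operators on the torus $(\mathbb Z/L\mathbb Z)^2$.

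**Theorem 1.2 (Regional stability).** *Fix $\epsilon\in(0,1)$. There are $c_0,\lambda_0>0$ with the following property. For $0<\lambda\le\lambda_0$ and every integer $L$ with $\lambda^{-9}\le L\le e^{c_0/\lambda}$, there is a deterministic center*
$$(m_c,E_c)=\lambda^2(\kappa,\nu)+O\big(\lambda^3\log(1/\lambda)\big)\tag{4}$$
*such that, with probability at least $1-L^{-10}$,*
$$E\notin\operatorname{spec}H_m^L\qquad\text{for all }(m,E)\in\mathcal C_\epsilon(1/L,m_0/2).$$
*For the QWZ model with symmetric $\xi$, one can take $E_c=0$.*

No density is required here, so Bernoulli disorder is allowed.

### 1.4. Comparison with the double-jump argument

This subsection is a comparison only. Let $G$ be the resolvent of a clean operator with gap $\mu\ll\lambda$. A single step $\lambda VG$ of the Neumann series has norm about $\lambda/\mu$. The insight of [TV] is that two consecutive steps can be small although one step is large. This happens if the noise has small matrix elements between eigenvectors and the spectrum does not cluster near the region.

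Both features are present here. The eigenvectors are plane waves, so the matrix elements have size about $\lambda/L$. Near a Dirac point, the sum $S$ of inverse squared distances to the eigenvalues is only $O(L^2\log(1/\mu))$. However, the criterion in [TV, Section 5.1] requires $(\lambda/L)\|\lambda V\|S$ to be small. This limits $L$ to about $\lambda^{-2}$, whereas localization requires $L\gg1/\mu$.

Our estimates also involve two factors of the noise, but we average before taking a norm. Put $\|G\|_*:=\max_x\|G\pi_x\|$. For deterministic Hermitian $G$, independence gives
$$\big\|\mathbf E[\lambda V\,G^2\,\lambda V]\big\|\le b^2\lambda^2\|G\|_*^2,\qquad\mathbf E[\lambda V\,G\,\lambda V]=\lambda^2\bigoplus_x\mathbf E[v_xG(x,x)v_x].\tag{5}$$
The first quantity is $O((\lambda/L)^2S)=O(\lambda^2\log(1/\mu))$, with no volume factor. It will be our small parameter. The second may be much larger than $\mu$, but it is the same matrix at every site, and it produces the shift (4). In the proof we estimate analogues of these two quantities for the random resolvent itself, resampling one site at a time.

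### 1.5. Organization of the paper

- Section 2 states the results in infinite volume and discusses their sharpness.
- Section 3 derives them from Theorem 1.2 and compares them with earlier work.
- Section 4 proves Theorem 1.2.
- Section 5 lists remaining questions, and Appendix A proves some standard estimates.

## 2. The phase diagram at weak disorder

### 2.1. General Dirac families

Let $P=\mathbf 1_{(-\infty,E]}(H_m)$. Let $X_1,X_2$ be the position operators and $\delta_1,\delta_2$ the basis vectors at the origin. Set
$$M(m,E):=\sum_x|x|^3\,\mathbf E\|P(x,0)\|^2,\qquad\operatorname{Ch}(m,E):=-4\pi\operatorname{Im}\sum_{j=1}^2\mathbf E\langle X_1P\delta_j,PX_2P\delta_j\rangle.$$
If $M(m,E)<\infty$, then the Chern number $\operatorname{Ch}(m,E)$ is well defined and is an integer [BES, PS]. Let $\operatorname{Ch}_\pm$ be the Chern numbers of the clean operators $A_{\pm m_0/2}$ at energy $0$.

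**Theorem 2.1.** *Assume that $\xi$ has a bounded density, and fix $\epsilon\in(0,1)$. There are $c_1,\lambda_0>0$ such that, for $0<\lambda\le\lambda_0$, there is a center satisfying (4) for which the following hold, with $\mathcal C:=\mathcal C_\epsilon(e^{-c_1/\lambda},m_0/2)$.*

*(a) (Localization.) There are $C_\lambda,c_\lambda>0$ such that, for all $(m,E)\in\mathcal C$ and $\eta\ne0$,*
$$\mathbf E\big\|(H_m-E-i\eta)^{-1}(x,y)\big\|^{1/16}\le C_\lambda e^{-c_\lambda|x-y|}.\tag{6}$$
*For each $m$, almost surely $H_m$ has only pure point spectrum in $\{E:(m,E)\in\mathcal C\}$.*

*(b) (Chern number.) On $\mathcal C$, $M$ is bounded. Moreover, $\operatorname{Ch}(m,E)$ equals $\operatorname{Ch}_+$ for $m>m_c$ and $\operatorname{Ch}_-$ for $m<m_c$.*

*(c) (Transition.) If $\operatorname{Ch}_+\ne\operatorname{Ch}_-$, then $M(m,E_c)$ is unbounded on $|m-m_c|\le e^{-c_1/\lambda}$.*

*For the QWZ model with symmetric $\xi$, one can take $E_c=0$.*

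### 2.2. The topological Anderson insulator

In the QWZ model, the odd parts of $h^{-1}$ integrate to zero. For both types of disorder, (3) gives $\nu=0$ and
$$\kappa=\int_{[-\pi,\pi]^2}\frac{w}{2w+2w_1w_2}\,\frac{dk}{(2\pi)^2}.$$
Since $0\le w_1w_2\le w$, we have $1/4\le\kappa\le1/2$. So the critical mass moves into the trivial phase.

**Corollary 2.1.** *Consider the QWZ model at energy $0$, with $\xi$ symmetric and of bounded density, and let $0<\lambda\le\lambda_0$.*

- *If $0<m\le m_c-e^{-c_1/\lambda}$, then $A_m$ has Chern number $0$, while $H_m$ has Chern number of modulus $1$. Almost surely, $H_m$ has dense pure point spectrum in a neighborhood of $0$.*
- *If $m_c+e^{-c_1/\lambda}\le m\le1/4$, then $H_m$ has Chern number $0$.*

Thus, if we fix a small $m>0$ and increase $\lambda$ from zero, the system becomes topological at $\lambda=(1+o(1))\sqrt{m/\kappa}$. The corollary follows from Theorem 2.1 and the first observation below.

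### 2.3. Sharpness

Consider the QWZ model, and pick $\xi_0$ in the support of $\xi$ with $|\xi_0|\ge1$. If $|m|,|E|\le\lambda/2$, then $E-\lambda\xi_0$ is an eigenvalue of some $h_m(k)$. Suppose that $\|v_x-\xi_0I\|\le\delta$ on a square of side $r$. The corresponding plane wave, multiplied by a tent function, gives a unit vector $\psi$ with
$$\|(H_m-E)\psi\|\le\lambda\delta+C/r.$$
A given square has this property with probability at least $e^{-C_\delta r^2}$. This has two consequences.

First, in $\mathbb Z^2$ such squares exist almost surely for all $\delta$ and $r$. Hence $[-\lambda/2,\lambda/2]\subset\operatorname{spec}H_m$ for $|m|\le\lambda/2$. The new phase therefore has no spectral gap at the Fermi level.

Second, take $\delta=1/20$, $r=\lceil20C/\lambda\rceil$, $m=m_c+\lambda/4$ and $E=E_c$. If $L\ge e^{C'/\lambda^2}$ with $C'$ large, then with high probability $H_m^L$ has an eigenvalue within $\lambda/10$ of $E_c$. So, for $\epsilon\le1/2$, the bound $\log L\le c_0/\lambda$ in Theorem 1.2 cannot be relaxed beyond $\log L=O(\lambda^{-2})$.

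### 2.4. A connection to effective medium theory

The model in [LCJS, GWATB] is the direct sum of a two-band block and its complex conjugate. The block has symbol
$$\alpha(\sin k_1\,\sigma_1-\sin k_2\,\sigma_2)+(m+\beta w)\sigma_3+\gamma w,\qquad\alpha\ne0,\quad|\gamma|<\beta.$$
It is a Dirac family for small $m_0$. Effective medium theory predicts a topological phase when the renormalized mass is negative and the renormalized Fermi energy lies in the renormalized gap. Theorem 2.1 confirms this at weak disorder, up to the factor $1-\epsilon$ and the exponentially small window. Formula (3) is the Born approximation to that theory.

## 3. From regional stability to localization

We prove Theorem 2.1, assuming Theorem 1.2. We use the fractional moment method [AM, ASFH, AG, Gr], and give the details because our potential is matrix valued.

### 3.1. Standard estimates

Put $s=1/16$ and $z=E+i\eta$ with $\eta\ne0$. In this section, $G_\Omega$ is the resolvent at $z$ of the restriction of $H_m$ to $\Omega\subset\mathbb Z^2$. We write $G=G_{\mathbb Z^2}$ and $G^L=(H_m^L-z)^{-1}$. The symbol $\mathbf E_{x,y}$ denotes the average over $v_x$ and $v_y$. The following lemma is proved in Appendix A.

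**Lemma 3.1.** *If $\xi$ has a bounded density, then:*

*(i) $\mathbf E_{x,y}\|G_\Omega(x,y)\|^{2s}\le C\lambda^{-2s}$.*

*(ii) $\big(\mathbf E_{x,y}\|G(x',y')\|^{2s}\big)^{1/2}\le C\,\mathbf E_{x,y}\|G(x',y')\|^s$ for all $x',y'$.*

*(iii) $\eta\,\mathbf E\|G(x,y)\|^2\le C\lambda^{-1}\mathbf E\|G(x,y)\|^s$ for $0<\eta\le1$.*

*(iv) If $z$ is at distance at least $\rho\in(0,1]$ from the spectrum, then $\|G(x,y)\|\le2\rho^{-1}e^{-c\rho\operatorname{dist}(x,y)}$. The same holds for $G^L$, with the torus distance.*

By (i) and Fatou's lemma, a fixed $E$ is almost surely not an eigenvalue of $H_m$.

### 3.2. Proof of part (a)

Apply Theorem 1.2 with $\epsilon/2$ in place of $\epsilon$. Take $L=2N+1$ to be the largest odd integer not exceeding $e^{c_0/\lambda}$, and put $c_1=c_0/3$. Fix $(m,E)\in\mathcal C$, so that $|m-m_c|\ge L^{-1/2}$. By (2), with probability at least $1-L^{-10}$,
$$\operatorname{dist}(z,\operatorname{spec}H_m^L)\ge\tfrac{\epsilon\theta}2L^{-1/2}.$$
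On this event, Lemma 3.1(iv) gives $\|G^L(0,x)\|\le e^{-c\sqrt L}$ for $|x|_\infty=N$.

Split $\mathbb Z^2$ into
$$B=\{|x|_\infty\le N\},\qquad\Gamma=\{|x|_\infty=N+1\},\qquad\Omega=\{|x|_\infty\ge N+2\}.$$
Identify the torus with $B$. Then $G_B=G^L+G^LWG_B$, where $W$ consists of the $O(L)$ hopping terms that wrap around the torus. These join sites with $|x|_\infty=N$. We use this identity on the event above and Cauchy–Schwarz on its complement. With Lemma 3.1(i), we obtain
$$\max_{|x|_\infty=N}\mathbf E\|G_B(0,x)\|^s\le C\lambda^{-s}\big(Le^{-c\sqrt L}+L^{-5}\big)\le C\lambda^{-s}L^{-5}.\tag{7}$$

Let $F(y)=\mathbf E\|G(0,y)\|^s$, so that $F\le C\lambda^{-s}$. For $y\in\Omega$, two applications of the resolvent identity give
$$G(0,y)=\sum_{x_1\in B,\ x_2,x_3\in\Gamma,\ x_4\in\Omega}G_B(0,x_1)A_m(x_1,x_2)G(x_2,x_3)A_m(x_3,x_4)G_\Omega(x_4,y).$$
There are $O(L^2)$ nonzero terms. Take $s$-th powers and average first over $v_{x_2},v_{x_3}$, which enter only the middle resolvent. The outer resolvents are independent of each other. Lemma 3.1(i) and (7) yield
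$$F(y)\le C\lambda^{-2s}L^{-3}\max_{|x_4|_\infty=N+2}\mathbf E\|G_\Omega(x_4,y)\|^s.$$
Next,
$$G_\Omega(x_4,y)=G(x_4,y)+\sum_{x_5\in\Omega,\ x_6\in\Gamma}G_\Omega(x_4,x_5)A_m(x_5,x_6)G(x_6,y).$$
The sum has $O(L)$ nonzero terms. Apply Cauchy–Schwarz in $\mathbf E_{x_4,x_5}$, followed by Lemma 3.1(i) and (ii). This bounds the $s$-th moment of each term by $C\lambda^{-s}F(y-x_6)$. Therefore
$$F(y)\le C\lambda^{-3s}L^{-2}\max_{|x|_\infty\le N+2}F(y-x)\le\tfrac12\max_{|x|_\infty\le N+2}F(y-x).$$
Iteration gives $F(y)\le C\lambda^{-s}2^{-\lfloor|y|_\infty/(N+2)\rfloor}$, which proves (6).

Now let $J$ be a compact interval in $\{E:(m,E)\in\mathcal C\}$. Almost surely its endpoints are not eigenvalues. By the RAGE theorem, in the form used in [Gr], the continuous part of the spectral measure of a basis vector $\delta$ gives $J$ the mass
$$\lim_{r\to\infty}\lim_{\eta\downarrow0}\frac\eta\pi\int_J\sum_{|x|>r}\big|\big((H_m-E-i\eta)^{-1}\delta\big)(x)\big|^2\,dE.$$
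By Lemma 3.1(iii), (6) and Fatou's lemma, this mass has expectation zero. ∎

### 3.3. Proof of parts (b) and (c)

Write $P$ as the integral of the resolvent around a rectangle. Its right side passes through $E$, and its other sides are at distance at least $1$ from the spectrum. On the right side, use (6) and
$$\|G(x,0)\|\le|\eta|^{s-1}\|G(x,0)\|^s,$$
noting that $|\eta|^{s-1}$ is integrable at $0$. On the other sides, use Lemma 3.1(iv). It follows that $\mathbf E\|P(x,0)\|$ decays exponentially, uniformly on $\mathcal C$. Hence $M$ is bounded on $\mathcal C$.

Next, consider a path of parameters $(m,E,\lambda)$ on which $M$ is bounded. Suppose that at each point of the path, $E$ is almost surely not an eigenvalue. We claim that $\operatorname{Ch}$ is constant on the path. Along a convergent sequence of parameters, $H_m-E$ converges in norm, so the projections converge strongly, almost surely. The bound on $M$ controls the spatial tails, so the vectors $X_iP\delta_j$ converge in $L^2(\mathbf P;\ell^2)$. Thus $\operatorname{Ch}$ is continuous. Being an integer, it is constant.

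Given $(m,E)\in\mathcal C$, move inside $\mathcal C$ to $(m,E_c)$ and then to $(m_c\pm m_0/2,E_c)$. From there, move linearly to $(\pm m_0/2,0)$ while decreasing $\lambda$ to $0$. On this last segment, Weyl's inequality keeps $E$ at distance at least $\theta m_0/4$ from the spectrum, so $M$ is bounded by Lemma 3.1(iv). This proves (b).

If $M(\cdot,E_c)$ were bounded on $|m-m_c|\le e^{-c_1/\lambda}$, the claim would give $\operatorname{Ch}_+=\operatorname{Ch}_-$. This proves (c). ∎

### 3.4. Comparison with earlier results

**Homogenization.** The closest rigorous works are those of Bal and Dang [BD] and Bal [Ba]. They show that rapidly oscillating potentials can change the topological phase of continuum Dirac operators. The second paper also treats random fluctuations, distinguishing genuine gaps from pseudo-gaps. These works compare the operator with its homogenized limit, with errors that are powers of the scale parameter. We treat the lattice model with i.i.d. disorder, and our undecided window is smaller than every power of $\lambda$.

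**The Lifshitz regime.** Completing a program of Spencer, Elgart [El] proved localization for the three-dimensional Anderson model up to a distance $\lambda^{4-\epsilon}$ from the renormalized band edge. We follow the same overall plan of subtracting a self-energy and then applying a finite-volume criterion. That proof expands in Feynman graphs, whereas ours works with the exact self-energy.

**Delocalization.** Part (c) uses the topological mechanism of Germinet, Klein and Schenker [GKS]. Panati, Rojas-Molina and Rossi [PRR] developed this mechanism for Chern insulators and proved part of the conjectured Haldane–Anderson phase diagram. What is new in (c) is the position of the transition, to exponential accuracy.

**Concentration of resolvents.** Black, Drogin and Hernández [BDH] combine concentration inequalities with mixed-norm resolvent bounds to study the weakly disordered Anderson model. Section 4 shares this viewpoint, but works at real energies. Its induction in small steps is modeled on proofs of local laws for random matrices.

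## 4. Proof of Theorem 1.2: regional stability

### 4.1. Setup

All operators now act on the torus. Write $q=(m,E)$ and $p=(k,q)$, and set
$$a(p):=h_m(k)-E,\qquad A_q:=A_m^L-E,\qquad H_q:=A_q+\lambda V,\qquad G_q:=H_q^{-1}.$$
Recall that $\|G\|_*=\max_x\|G\pi_x\|$. We put $\|G_q\|_*=\infty$ if $H_q$ is singular. Note that
$$\|G\psi\|\le\|G\|_*\sum_x|\psi(x)|,\qquad\|G\|_*\le\|G\|\le L\|G\|_*.\tag{8}$$

Let $\mathcal K=\frac{2\pi}L\mathbb Z^2$. A disc of radius $r\ge1/(2L)$ contains $O(L^2r^2)$ points of $\mathcal K$. Summing dyadically, we find $C_1=C_1(\epsilon,\theta)\ge1$ such that
$$\frac1{L^2}\sum_{k\in\mathcal K\cap(k_0+[-\pi,\pi)^2)}\Big(\frac4{\epsilon\theta(|k-k_0|+\mu)}\Big)^2\le C_1\log\frac2\mu\tag{9}$$
for all $k_0\in\mathbb R^2$ and $\frac1{2L}\le\mu\le1$. Define
$$K(\mu):=8\sqrt{C_1\log(2/\mu)},\qquad K:=2K\big(\tfrac1{2L}\big),\qquad\tau:=L^{-15}.$$
Since $\lambda\log L\le c_0$,
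$$\lambda^2K^2\le Cc_0\lambda\qquad\text{and}\qquad\lambda^2K^2\le Cc_0^2/\log L.\tag{10}$$
No constant $C$ below depends on $c_0$. We choose $c_0$ small first, and then $\lambda_0$.

Let $\mathcal Q:=L^{-2}\mathbb Z^2\cap[-2,2]^2$. Call $q\in\mathcal Q$ *good* if $\mathbf P(\|G_q\|_*>K)\le\tau$. By Weyl's inequality, grid points within $O(\lambda)$ of $(\pm m_0/2,0)$ are good. Define
$$\hat G_q:=\begin{cases}G_q&\text{if }\|G_q\|_*\le K,\\0&\text{otherwise,}\end{cases}\qquad\bar G_q:=\mathbf E\hat G_q.$$
The operator $\bar G_q$ is Hermitian and commutes with translations.

A superscript $x$ will mean that $v_x$ has been replaced by an independent copy $v_x'$. We use two standard inequalities [BLM, Ta].

- *Efron–Stein.* For a vector-valued $f=f(V)$, we have $\mathbf E\|f-\mathbf Ef\|^2\le\frac12\sum_x\mathbf E\|f-f^x\|^2$.
- *Talagrand.* Let $\mathbf P(\mathcal A)\ge1/2$ and $t>0$. With probability at least $1-2e^{-t^2/4}$, the following holds: for every choice of weights $\alpha_x\ge0$, there is $V'\in\mathcal A$ with $\sum_{x:\,v_x\ne v'_x}\alpha_x\le t\|\alpha\|_2$.

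### 4.2. The variance estimate

The first bound in (5) takes the following form.

**Lemma 4.1.** *Let $q\in\mathcal Q$ and $1\le K'\le K$, and assume that $\mathbf P(\|G_q\|_*>K')\le\tau$. Then $\|\bar G_q^{-1}\|\le C$, and for every vector $u$,*
$$\mathbf E\|(\hat G_q-\bar G_q)u\|^2\le C\lambda^2K'^2\|\bar G_qu\|^2,\qquad\mathbf E\|\hat G_qu\|^2\le2\|\bar G_qu\|^2.$$

*Proof.* We drop the subscript $q$ and take $\|u\|=1$. Let $W_x:=H-H^x=\lambda(v_x-v'_x)\pi_x$. If $\|G\|_*$ and $\|G^x\|_*$ are both at most $K'$, then $\hat G^x-\hat G=G^xW_xG$. In this case the operator $W_x(G^x)^2W_x$ satisfies
$$\|W_x(G^x)^2W_x\|\le4b^2\lambda^2K'^2,$$
and it is supported at the site $x$. Hence
$$\|(\hat G^x-\hat G)u\|^2=\langle Gu,W_x(G^x)^2W_xGu\rangle\le4b^2\lambda^2K'^2|(\hat Gu)(x)|^2.$$
The remaining event has probability at most $2\tau$, and on it the left side is at most $4L^2K^2$, by (8). The Efron–Stein inequality gives
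$$\mathbf E\|(\hat G-\bar G)u\|^2\le2b^2\lambda^2K'^2\,\mathbf E\|\hat Gu\|^2+4\tau L^4K^2.$$
Since $\|H\|\le C$, we have $\mathbf E\|\hat Gu\|^2\ge c$. Also $4\tau L^4K^2\le\lambda^2$. So the right side is at most $C\lambda^2K'^2\,\mathbf E\|\hat Gu\|^2$.

By (10), $C\lambda^2K'^2\le1/2$. The identity
$$\mathbf E\|\hat Gu\|^2=\|\bar Gu\|^2+\mathbf E\|(\hat G-\bar G)u\|^2$$
then gives $c\le\mathbf E\|\hat Gu\|^2\le2\|\bar Gu\|^2$. All the assertions follow. ∎

### 4.3. The self-energy and the critical point

For good $q$, define the *self-energy* $\Sigma_q:=\bar G_q^{-1}-A_q$. Let $\Sigma(k,q)$, $k\in\mathcal K$, be its symbol, which is a Hermitian $2\times2$ matrix.

**Lemma 4.2.** *Let $p=(k,q)$ and $p'=(k',q')$, where $k,k'\in\mathcal K$ and $q,q'$ are good. Then*
$$\|\Sigma(p)\|\le C\lambda,\qquad\|\Sigma(p)-\Sigma(p')\|\le C\lambda^2K^2|p-p'|.$$

*Proof.* The product $H_q\hat G_q$ is the identity times the indicator of $\{\|G_q\|_*\le K\}$. Take its expectation and multiply on the right by $\bar G_q^{-1}$. This gives
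$$\Sigma_q=\lambda\,\mathbf E[V\hat G_q]\,\bar G_q^{-1}+O(\tau).\tag{11}$$
The first bound now follows from Lemma 4.1.

For the second bound, let $U_k$ be multiplication by $e^{ik\cdot x}$. For each operator $X_q$ above, write $X_p:=U_k^*X_qU_k$. This conjugation leaves $V$ unchanged and shifts symbols by $k$. In particular, $\Sigma_p$ acts on constant vectors as $\Sigma(p)$. The difference
$$\Delta:=H_{p'}-H_p=A_{p'}-A_p$$
is deterministic, and $\|\Delta\|\le C|p-p'|$.

Outside an event of probability at most $2\tau$, the resolvent identity reads $\hat G_p-\hat G_{p'}=\hat G_p\Delta\hat G_{p'}$. On the exceptional event the right side vanishes and the left side has norm at most $LK$. Therefore
$$\bar G_p-\bar G_{p'}=\mathbf E[\hat G_p\Delta\hat G_{p'}]+O(\tau LK).$$
Put $Y_p:=(\hat G_p-\bar G_p)\bar G_p^{-1}$, which has mean zero. Multiplying by $\bar G_p^{-1}$ on the left and by $\bar G_{p'}^{-1}$ on the right, we get
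$$\Sigma_{p'}-\Sigma_p=\mathbf E[Y_p^*\Delta Y_{p'}]+O(\tau LK).$$
By Lemma 4.1, $\mathbf E\|Y_pu\|^2\le C\lambda^2K^2\|u\|^2$, and likewise for $p'$. By Cauchy–Schwarz, the first term has norm at most $C\lambda^2K^2|p-p'|$. If $p\ne p'$, then $|p-p'|\ge L^{-2}$, so the second term obeys the same bound. ∎

We now extend $\Sigma$ to all of $\mathbb R^4$. Each of its four real coordinates is a function $f$ with Lipschitz constant $\gamma=C\lambda^2K^2$. Extend it by McShane's formula $\inf_{p'}(f(p')+\gamma|p-p'|)$, and truncate the result at $\pm C\lambda$. By (10), for small $c_0$,
$$\|\Sigma(p)\|\le C\lambda,\qquad\|\Sigma(p)-\Sigma(p')\|\le\lambda|p-p'|\qquad(p,p'\in\mathbb R^4).\tag{12}$$

The function $a$ has bounded second derivatives, $a(0)=0$, and $Da(0)=\ell$. By (12), the map
$$p\mapsto p-\ell^{-1}\big(a(p)+\Sigma(p)\big)$$
is a contraction of a ball $\{|p|\le C\lambda\}$ into itself. So $a+\Sigma$ has a unique zero $p_c=(k_c,m_c,E_c)$ in this ball. We take $(m_c,E_c)$ as the center.

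The function $a(p)-a(p_c)-a(p-p_c)$ vanishes at $p_c$ and has derivative $O(|p_c|)$. Together with (12), this shows that
$$a(p)+\Sigma(p)=a(p-p_c)+O(\lambda|p-p_c|).\tag{13}$$
The error is proportional to the distance from $p_c$, so (13) remains useful at exponentially small distances.

### 4.4. Propagating stability through the cone

Let $\mathcal C^+:=\mathcal C_{\epsilon/2}\big(\frac1{2L},m_0\big)$. For $q\in\mathcal C^+$, write $\mu=|m-m_c|$, and note that $K(\mu)\le K/2$.

**Lemma 4.3.** *If $q\in\mathcal Q\cap\mathcal C^+$ is good, then $\mathbf P(\|G_q\|_*>K(\mu))\le\tau$.*

*Proof.* Let $k\in k_c+[-\pi,\pi)^2$ and $p=(k,q)$. Each eigenvalue $\zeta$ of $h_{m-m_c}(k-k_c)$ lies outside $I(m-m_c)$, so
$$|\zeta-(E-E_c)|\ge\tfrac\epsilon2|\zeta|\ge\tfrac{\epsilon\theta}2(|k-k_c|+\mu).$$
Also $|p-p_c|\le|k-k_c|+2\mu$. By (13),
$$\big\|(a(p)+\Sigma(p))^{-1}\big\|\le\frac4{\epsilon\theta(|k-k_c|+\mu)}.$$
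For $k\in\mathcal K$, this inverse is the symbol of $\bar G=\bar G_q$. Let $u$ be one of the $2L^2$ standard basis vectors. Plancherel's identity and (9) give
$$\|\bar Gu\|^2\le C_1\log(2/\mu)=K(\mu)^2/64.\tag{14}$$
By Lemma 4.1 and Markov's inequality, the event
$$\mathcal A:=\{\|G\|_*\le K,\ \|Gu\|^2\le K(\mu)^2/8\}$$
has probability at least $3/4-\tau\ge1/2$.

Apply Talagrand's inequality with $t=1/(4b\lambda K)$, and suppose that $V$ satisfies its conclusion. Given any vector $\psi$, choose $V'\in\mathcal A$ for the weights $\alpha_x=|\psi(x)|$. Let $G'$ be the corresponding resolvent. Then
$$\psi=G'H\psi+\lambda G'(V'-V)\psi.$$
By (8), the last term has norm at most $2b\lambda Kt\|\psi\|=\|\psi\|/2$. Hence $\|\psi\|\le2\|G'H\psi\|$.

This shows first that $H$ has trivial kernel. Taking $\psi=Gu$, we then obtain
$$\|Gu\|^2\le4\|G'u\|^2\le K(\mu)^2/2.$$
If this holds for every basis vector $u$, then $\|G\|_*\le K(\mu)$. The total failure probability is at most $4L^2e^{-t^2/4}$. By (10), this is at most $\tau$ for small $c_0$. ∎

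Suppose that $\|G_q\|_*\le K/2$ and $|q'-q|_1\le L^{-2}$. By (8), $\|G_q(H_{q'}-H_q)\|\le K/(2L)\le1/2$. Therefore $H_{q'}$ is invertible, and
$$\|G_{q'}\|_*=\big\|\big(1+G_q(H_{q'}-H_q)\big)^{-1}G_q\big\|_*\le K.\tag{15}$$
By Lemma 4.3, every grid neighbor of a good point of $\mathcal C^+$ is thus good.

Each point of $\mathcal Q\cap\mathcal C^+$ is joined to a good point by a grid path inside $\mathcal C^+$. To see this, first move $E$ to the grid value nearest to $E_c$, and then move $m$ to the grid value nearest to $m_c\pm m_0/2$. The endpoint is good by Weyl's inequality. By induction backwards along the path, all points of $\mathcal Q\cap\mathcal C^+$ are good.

Since $|\mathcal Q|\le25L^4$, Lemma 4.3 and the union bound show that, with probability at least $1-L^{-10}$, we have $\|G_q\|_*\le K/2$ at all these points. By (2), each point of $\mathcal C_\epsilon(1/L,m_0/2)$ is within $\ell^1$-distance $L^{-2}$ of one of them. Now (15) proves the spectral assertion of Theorem 1.2.

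### 4.5. Locating the center

To prove (4), we use the second quantity in (5). Let $q$ be a grid point nearest to $(m_c+\lambda^3,E_c)$. Then $q\in\mathcal C^+$ and $\mu=m-m_c$ is of order $\lambda^3$. By Lemma 4.3, Lemma 4.1 applies with $K'=K(\mu)=O(\sqrt{\log(1/\lambda)})$.

Fix a unit vector $u$ and put $\psi=\hat G\bar G^{-1}u$. Then $\mathbf E\psi=u$ and $\mathbf E\|\psi\|^2\le2$. By (11),
$$\Sigma_qu=\lambda\mathbf E[V\psi]+O(\tau).$$
Since $\psi^x$ is independent of $v_x$, we have $\mathbf E[v_x\psi^x(x)]=0$. Outside an event of probability at most $2\tau$, we have $\psi-\psi^x=-\hat GW_x\psi^x$. Hence
$$\mathbf E[v_x\psi(x)]=-\lambda\,\mathbf E\big[v_x\hat G(x,x)(v_x-v'_x)\psi^x(x)\big]+O(\tau LK^2).$$
If we replace $\hat G(x,x)$ by its mean $\bar G(0,0)$, the expectation on the right becomes $\mathbf E[v_0\bar G(0,0)v_0]\,u(x)$. By Lemma 4.1, (14) and Cauchy–Schwarz, the replacement changes this expectation by at most $C\lambda K'^2(\mathbf E|\psi(x)|^2)^{1/2}$. Summing squares over $x$, we obtain
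$$\Sigma(k,q)=-\lambda^2\mathbf E[v_0\bar G(0,0)v_0]+O\big(\lambda^3\log(1/\lambda)\big)\qquad(k\in\mathcal K).\tag{16}$$

Next we compute $\bar G(0,0)$, which is the average of the symbol of $\bar G$. Since $|E-E_c|\le L^{-2}\le\lambda\mu$, (13) and (1) show that this symbol equals
$$h_\mu(k-k_c)^{-1}+O\Big(\frac\lambda{|k-k_c|+\mu}\Big).$$
The error has average $O(\lambda)$. The main term has gradient $O(\mu^{-2})$, so its average differs from its normalized integral by $O(L^{-1}\mu^{-2})=O(\lambda^3)$. Finally,
$$\|h_\mu(k)^{-1}-h(k)^{-1}\|\le\frac{C\mu}{|k|(|k|+\mu)},$$
and the right side has integral $O(\mu\log(1/\mu))$. Thus $\bar G(0,0)=R+O(\lambda)$.

Use (16) at the point of $\mathcal K$ nearest to $k_c$. By (12),
$$a(p_c)=-\Sigma(p_c)=\lambda^2\mathbf E[v_0Rv_0]+O\big(\lambda^3\log(1/\lambda)\big).$$
Now $a(p_c)=\ell(p_c)+O(|p_c|^2)$ and $p_c=O(\lambda)$. This gives first $p_c=O(\lambda^2)$, and then (4).

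It remains to treat the QWZ model with symmetric $\xi$. Put $p^\dagger=(-k,m,-E)$ and $\Theta(X)=-\sigma_1\overline X\sigma_1$, where the bar here denotes complex conjugation. Then $a(p^\dagger)=\Theta(a(p))$, and $\Theta(v_x)$ has the same law as $v_x$. Applied to operators, $\Theta$ preserves $\|\cdot\|_*$ and commutes with inversion. So the good set is invariant under $E\mapsto-E$, and $\Sigma(p^\dagger)=\Theta(\Sigma(p))$ at good points.

In Subsection 4.3 we may therefore use the extension $\frac12\big(\Sigma(p)+\Theta(\Sigma(p^\dagger))\big)$, which still satisfies (12). For this extension, $p_c^\dagger$ is also a zero of $a+\Sigma$. Uniqueness gives $p_c^\dagger=p_c$, so $E_c=0$. This completes the proof of Theorem 1.2. ∎

## 5. Concluding remarks

### 5.1. The critical window

One expects the transition at energy $E_c$ to occur at a single value of $m$. We do not prove this. Our window comes from the requirement that $\lambda^2\log^2L$ be small. One logarithm arises from the sum (9), and the other from the union bound in Lemma 4.3. Removing one of them would give a window $e^{-c/\lambda^2}$. By Subsection 2.3, Theorem 1.2 cannot be pushed further than that.

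### 5.2. Other energies and other laws

Theorem 2.1 makes no claim about energies inside the renormalized bands. The bounded density of $\xi$ enters only through Lemma 3.1. For Bernoulli disorder, Theorem 1.2 holds, but we have not proved localization in infinite volume.

## Appendix A. Proof of Lemma 3.1

Taking adjoints, we may assume $\eta>0$.

**Parts (i) and (ii).** The matrices $v_x,v_y$ depend on $r\le4$ independent copies $\xi_1,\dots,\xi_r$ of $\xi$. They act in the range of the projection $\Pi$ onto the two sites, which has rank at most four. Fix all other variables. By the resolvent identity and Cramer's rule, each entry of $G_\Omega$ equals $f/g$, where $f$ and $g\not\equiv0$ are polynomials of degree at most four in the $\xi_j$.

On this finite-dimensional space of polynomials all norms are equivalent. Let $\|f\|$ be the supremum of $|f|$ on the polydisc $\{|\xi_j+2i|\le1\}$. The multivariate Remez inequality [BG] states that
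$$\operatorname{meas}\{\zeta\in[-b,b]^r:|g(\zeta)|\le t\|g\|\}\le Ct^{1/4}$$
for every nonzero polynomial $g$ of degree at most four. Since $\xi$ has a bounded density, it follows that $\mathbf E_{x,y}|g|^{-t}\le C\|g\|^{-t}$ for $t\in\{s,2s\}$. It also follows that $|f|\ge c\|f\|$ with probability at least $1/2$. Hence
$$c\,(\|f\|/\|g\|)^t\le\mathbf E_{x,y}|f/g|^t\le C\,(\|f\|/\|g\|)^t\qquad(t\in\{s,2s\}).$$
Applying this to each entry proves (ii).

For complex $\xi_j$ in the polydisc, $\operatorname{Im}(H_m-z)\le-\eta-\lambda\Pi$. So the resolvent exists, and $\psi=G_\Omega\Pi\phi$ satisfies
$$\lambda\|\Pi\psi\|^2\le|\langle\psi,\Pi\phi\rangle|.$$
Thus $\|\Pi G_\Omega\Pi\|\le1/\lambda$. For the entries of $G_\Omega(x,y)$ this gives $\|f\|\le\|g\|/\lambda$, which proves (i).

**Part (iii).** Put
$$J_x:=\operatorname{tr}\operatorname{Im}G(x,x)=\eta\sum_y\|G(x,y)\|_{\mathrm{HS}}^2.$$
Let $G^x$ be the resolvent with $v_x$ replaced by an independent copy $v'_x$. Then
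$$G(x,y)=\big(1+\lambda G(x,x)(v'_x-v_x)\big)G^x(x,y).$$
So $\eta\|G(x,y)\|^2$ is bounded both by $J_x$ and by $C(1+J_x)\|G^x(x,y)\|^2$. It follows that
$$\eta\|G(x,y)\|^2\le C(1+J_x)\|G^x(x,y)\|^s.$$

By the Schur complement formula, $\operatorname{tr}G(x,x)$ is a sum of two terms $(\lambda\xi_j+z_j)^{-1}$. Here $\xi_j$ is a diagonal entry of $v_x$, and $z_j$ lies in the lower half-plane and does not depend on $\xi_j$. Since
$$\int_{\mathbb R}\operatorname{Im}(\lambda t+z_j)^{-1}\,dt=\pi/\lambda,$$
the average of $J_x$ over $v_x$ is at most $C/\lambda$. As $G^x$ does not depend on $v_x$, part (iii) follows.

**Part (iv).** This is the Combes–Thomas estimate. Conjugate $H_m$ by the bounded multiplication operator
$$\exp\big(c\rho\min\{\operatorname{dist}(\cdot,y),\operatorname{dist}(x,y)\}\big).$$
The hopping has range one, so for small $c$ this changes $H_m$ by at most $\rho/2$ in norm. The conjugated resolvent therefore has norm at most $2/\rho$, which gives the bound. The same argument applies on the torus. ∎
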